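# Cohomology of stacks without symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $p\colon\mathcal X\to X$ be a good moduli space. We use cohomological Hall induction to decompose the direct image along $p$ of:

1. any pure complex of mixed Hodge modules, however singular $\mathcal X$ is,
2. the Donaldson–Thomas sheaf, when $\mathcal X$ is oriented $(-1)$-shifted symplectic, and
3. the dualizing complex, when $\mathcal X$ is quasi-smooth,

with no symmetry condition on tangent spaces. This extends the cohomological integrality theorems of Bu–Davison–Ibáñez Núñez–Kinjo–Pădurariu and Hennecart–Kinjo. In case (2) we construct BPS sheaves and show that their multiplicities are explicit ideals of polynomial rings. This decomposition always holds on perverse cohomology. It holds in the derived category under the two auxiliary hypotheses of the earlier theorems, and we show that neither can be dropped.

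## 1 Introduction

All stacks are over $\mathbb C$, and all coefficients are rational.

### 1.1 Motivations

**1.1.1.** A stack with positive-dimensional stabilizers usually has infinite-dimensional cohomology. A cohomological integrality theorem rebuilds this cohomology from finitely many finite-dimensional pieces, attached to tori in the stabilizers.

**1.1.2. Historical background.** For symmetric quivers such a theorem was conjectured by Kontsevich–Soibelman [KS] and proved by Efimov [Ef]. Meinhardt–Reineke [MR] identified the pieces with intersection cohomology, and Davison–Meinhardt [DM] treated quivers with potential. Bu, Davison, Ibáñez Núñez, Kinjo and Pădurariu [BDIKP, Theorem 1.2.12] then proved
$$
p_*\varphi_{\mathcal X}\cong\bigoplus_{(F,\alpha)\in\mathsf{Face}^{\rm sp}(\mathcal X)}\bigl(g_{\alpha*}\mathcal{BPS}_{X_\alpha}\otimes \mathrm H^*(\mathrm B\mathbb G_{\rm m}^{\dim F})_{\rm vir}\bigr)^{\operatorname{Aut}(\alpha)}\tag{1.1}
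$$
for almost orthogonal oriented $(-1)$-shifted symplectic stacks, with parallel results for smooth and $0$-shifted symplectic stacks. Hennecart–Kinjo [HK] weakened orthogonality to almost symmetry: the tangent space at each closed point is self-dual under the neutral component of the stabilizer.

**1.1.3.** Symmetry is built into the formulation of (1.1). It makes $p$ small, so the BPS sheaf can be defined as the lowest perverse cohomology of $p_*\varphi_{\mathcal X}$. This sheaf is then globally defined and maps to $p_*\varphi_{\mathcal X}$. Symmetry also makes Hall induction independent of a choice of chamber, on perverse cohomology. These properties fail in general, for instance at a non-generic stability condition.

There is a second restriction. Kinjo [Ki2] showed that $p_*M$ is pure for every pure complex $M$, whereas the theorems above identify its summands only for the constant sheaf on a smooth stack.

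**Question 1.1.4.** What replaces (1.1) without symmetry? What are the summands of $p_*M$ for an arbitrary pure complex, such as the intersection complex of a singular stack?

The second question extends [BDIKP, Question 1.1.8]. We answer both.

### 1.2 Main results

**1.2.1. Assumptions.** We use the language of faces, recalled in §2.1, and consider the following conditions.

- (i) $\mathcal X$ has affine diagonal and a good moduli space $p\colon\mathcal X\to X$.
- (ii) $\mathcal X$ has quasi-compact connected components and quasi-compact graded points.
- (iii) For each special face $(F,\alpha)$, the stack $\mathcal X_\alpha$ has a global equivariant parameter: a collection of line bundles whose weights form a basis of $F^\vee$.

These are the hypotheses of [BDIKP, §1.2.5] with orthogonality deleted.

**1.2.2. Cohomological integrality theorem: pure complexes.** For a face $(F,\alpha)$ put $S_\alpha=\operatorname{Sym}(F^\vee\otimes\mathbb L)$, the cohomology ring of $\mathrm B\mathbb G_{\rm m}^{\dim F}$. Let $X_\alpha^{\rm s}\subset X_\alpha$ be the open set over which the stabilizers of $\mathcal X_\alpha$ have dimension $\dim F$. When $\mathcal X_\alpha$ is irreducible, let $\mathcal{IC}^\circ_{X_\alpha}$ be $\mathcal{IC}_{X_\alpha}$ if $X^{\rm s}_\alpha\neq\emptyset$, and zero otherwise.

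A complex $M$ on $\mathcal X$ has a hyperbolic restriction $M_\sigma$ to $\mathcal X_\alpha$ for each chamber $\sigma\subset F$. For pure $M$, let $C_\sigma\subset{}^{\rm p}\mathcal H(p_{\alpha*}M_\sigma)$ be the sum of the simple summands whose support meets $X_\alpha^{\rm s}$.

**Theorem 1.2.3** (Theorem 3.1.3, Proposition 3.2.2, §5.1). *Let $\mathcal X$ satisfy (i) and (ii), and let $M$ be pure. Each $C_\sigma$ has the form $B\otimes S_\alpha$ with $B$ bounded. There is a canonical $\operatorname{Aut}(\alpha)$-equivariant torsion-free $S_\alpha$-module $\Lambda_\alpha=\sum_\sigma C_\sigma$, containing each $C_\sigma$ with torsion quotient, such that Hall induction gives*
$$
\bigoplus_{(F,\alpha)\in\mathsf{Face}^{\rm sp}(\mathcal X)}(g_{\alpha*}\Lambda_\alpha)^{\operatorname{Aut}(\alpha)}\cong{}^{\rm p}\mathcal H(p_*M)\cong p_*M .
$$
*If $\mathcal X$ is irreducible and $M=\mathcal{IC}_{\mathcal X}$, the maximal central face contributes $\mathcal{IC}_X^\circ\otimes\mathrm H^*(\mathrm B\mathbb G_{\rm m}^{\operatorname{crk}\mathcal X})_{\rm vir}$.*

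At a general point of a support, the sum $\sum_\sigma C_\sigma$ is formed inside the localized equivariant stalk of $M$: see §3.2.7.

**1.2.4. Cohomological integrality theorem: $(-1)$-shifted symplectic case.** Here $\Lambda_\alpha$ can be computed. For $w\in F^\vee$, let $r_w$ be the rank of the weight $w$ part of $\mathbb T_{\mathcal X}|_{\mathcal X_\alpha}$. The symplectic form gives $r_{-w}=-r_w$. Put
$$
e_\sigma=\prod_{r_w>0,\ w|_\sigma<0}w^{r_w},\qquad J_\alpha=\sum_\sigma e_\sigma S_\alpha\subset S_\alpha,\qquad\rho_\alpha=\sum_{r_w>0}r_w,
$$
and $J_{\alpha,\rm vir}=\mathbb L^{(\dim F-\rho_\alpha)/2}\otimes J_\alpha$.

**Theorem 1.2.5** (§§4.1–4.2). *Let $\mathcal X$ be an oriented $(-1)$-shifted symplectic stack satisfying (i) and (ii).*

*(a) There are canonical $\operatorname{Aut}(\alpha)$-equivariant monodromic mixed Hodge modules $\mathcal{BPS}^\alpha_X$ on $X_\alpha$. In every critical chart $(\mathcal U,f)$ they are isomorphic to $\varphi_f\,\mathcal{IC}^\circ_{U_\alpha}$. Hall induction gives a canonical isomorphism*
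$$
\bigoplus_{(F,\alpha)\in\mathsf{Face}^{\rm sp}(\mathcal X)}\bigl(g_{\alpha*}\mathcal{BPS}_X^\alpha\otimes J_{\alpha,\rm vir}\bigr)^{\operatorname{Aut}(\alpha)}\cong{}^{\rm p}\mathcal H(p_*\varphi_{\mathcal X}).\tag{1.2}
$$

*(b) If (iii) also holds, then (1.2) lifts to an isomorphism with $p_*\varphi_{\mathcal X}$ itself.*

For almost symmetric stacks all $r_w$ vanish, and we recover (1.1) and its extension in [HK]. Neither result is used in the proof. Dimensional reduction gives a version for all quasi-smooth stacks (§5.2).

Part (a), suitably read, needs only (i): see §4.3.1. One might hope that the same is true of part (b). It is not.

**Theorem 1.2.6** (§4.3.2). *There is an orthogonal oriented $(-1)$-shifted symplectic stack satisfying (i) and (ii), and another satisfying (i) and (iii), for which $p_*\varphi_{\mathcal X}$ is not the sum of its shifted perverse cohomology sheaves.*

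**1.2.7. Idea of the proof.** We sort the supports of $p_*M$ by the maximal torus of their generic stabilizer. Two weight arguments show that each multiplicity space is generated by Hall induction and is torsion-free. It can therefore be computed by localization.

Vanishing cycles do not preserve supports, so this description does not glue between critical charts. We replace it by an intrinsic one: the BPS summand is the part killed by Chern characters of bundles of weight zero. Finally, a Chern character of $\mathbb T_{\mathcal X}$ acts injectively on the non-symmetric summands, and this forces the obstruction to splitting to vanish.

**1.2.8. Relation to other works.** Several ingredients are borrowed. Stratification by tori in stabilizers follows Quillen [Qu]. Reading multiplicities off the map from costalks to stalks is due to de Cataldo–Migliorini [dCM], and §3.2.5 adapts Deligne [De, §8.2]. The Euler classes in §4.1 are the shuffle kernels of [KS].

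Comparing chambers after localization is the mechanism behind the $R$-matrices of Maulik–Okounkov [MO]. For hyperbolic restriction and Donaldson–Thomas sheaves, see Khan–Ravi [KR]. Bu–Hennecart [BH] prove Mackey formulas for induction and restriction on smooth stacks, and Bu–Pădurariu–Toda [BPT] construct semiorthogonal decompositions related to (1.1).

### Notations and conventions

- Complexes are monodromic mixed Hodge complexes, as in [BDIKP, §5]. On a derived stack they live on the classical truncation. The functor $\varphi_f$ is normalized to be t-exact.
- A *pure complex* on $\mathcal X$ is a bounded constructible complex of mixed Hodge modules of weight zero. We allow a twist by a power of $\mathbb L^{1/2}$, and ignore it in weight arguments.
- We write ${}^{\rm p}\mathcal H(K)=\bigoplus_i{}^{\rm p}\mathcal H^i(K)[-i]$. Subobjects and modules are graded, and Tate twists in multiplication maps are suppressed. *Torsion-free* means that non-zero homogeneous elements act injectively.
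- Invariants of a finite group are identified with coinvariants.
- Chern characters of perfect complexes are taken in absolute Hodge cohomology, extended from schemes to stacks by descent. They therefore act on complexes.

## 2 Faces and Hall induction

### 2.1 Recollections

In §§2–3, the stack $\mathcal X$ satisfies (i) and (ii).

**2.1.1. Faces.** We follow [BHIK] and [BDIKP, §2]. A *face* $(F,\alpha)$ consists of a finite-dimensional $\mathbb Q$-vector space $F$ and a connected component $\mathcal X_\alpha$ of the stack of $F^\vee$-graded points. A point of $\mathcal X_\alpha$ is a point $x\in\mathcal X$ with a rational homomorphism to $G_x$ from the torus with cocharacter space $F$.

All our faces are *non-degenerate*: these homomorphisms have finite kernel. The group $\operatorname{Aut}(\alpha)\subset\mathrm{GL}(F)$ is the stabilizer of the component. A face is *special* if it cannot be enlarged without changing $\mathcal X_\alpha$. Sums over faces run over isomorphism classes.

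The stack $\mathcal X_\alpha$ has a good moduli space $p_\alpha\colon\mathcal X_\alpha\to X_\alpha$. The map $g_\alpha\colon X_\alpha\to X$ induced by $\mathrm{tot}_\alpha\colon\mathcal X_\alpha\to\mathcal X$ is finite, and $\operatorname{Aut}(\alpha)$ is finite. A connected $\mathcal X$ has finitely many special faces. The initial one, $\alpha_{\rm ce}$, has dimension $\operatorname{crk}\mathcal X$ and satisfies $\mathcal X_{\alpha_{\rm ce}}=\mathcal X$. For special $\alpha$ we have $\operatorname{crk}\mathcal X_\alpha=\dim F$. See [BDIKP, §§2.2.6, 2.3, 8.1.3].

Components of graded points of $\mathcal X_\alpha$ are components of graded points of $\mathcal X$. Hence $\mathcal X_\alpha$ inherits (i) and (ii), and also (iii) when it holds.

For a perfect complex $E$ on $\mathcal X_\alpha$, or pulled back from $\mathcal X$, put
$$
\mathrm{ch}_k^\alpha(E)=\sum_{w\in F^\vee}\operatorname{rk}(E_w)\,w^k/k!\in S_\alpha .
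$$

**2.1.2. Hall induction.** A chamber $\sigma\subset F$ of the cotangent arrangement gives a correspondence
$$
\mathcal X_\alpha\xleftarrow{\ \mathrm{gr}_\sigma\ }\mathcal X_\sigma^+\xrightarrow{\ \mathrm{ev}_\sigma\ }\mathcal X
$$
over $X$, with $\mathrm{ev}_\sigma$ proper and representable [BDIKP, §8.1.3]. Attracting directions have weights positive on $\sigma$. Put $M_\sigma=\mathrm{gr}_{\sigma*}\mathrm{ev}_\sigma^!M$. The counit of adjunction gives
$$
\mathrm{Ind}_\sigma\colon g_{\alpha*}p_{\alpha*}M_\sigma\to p_*M,
$$
and $\mathrm{Ind}_{\gamma\sigma}\circ\gamma=\mathrm{Ind}_\sigma$ for $\gamma\in\operatorname{Aut}(\alpha)$. We use the same notation on perverse cohomology and write $\mathrm{Ind}=\sum_\sigma\mathrm{Ind}_\sigma$. Refining the arrangement only repeats the same correspondences [BDIKP, §2.3.5], so we refine it freely.

**2.1.3. Local models.** Let $x$ be the closed point over $z\in X$. By [AHR, Theorem 4.12], over an étale neighbourhood of $z$ the classical stack is $Y/G$, where $Y$ is affine, $G=G_x$ is reductive and $x\in Y$ is fixed. We call this a *local model centred at $z$*. It satisfies (ii).

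In a local model, $\mathcal X_\alpha$ and $\mathcal X_\sigma^+$ are components of $Y^T/L$ and $Y^{\sigma,+}/P_\sigma$. Here $T\subset G$ is a torus with centralizer $L$, and $P_\sigma$ is the parabolic subgroup given by $\sigma$. The weights of characters of $L$ span $F^\vee$: take determinants of the $T$-weight spaces of a faithful representation.

After an étale base change on $X$, or restriction to a closed substack, $\mathcal X_\alpha$ and $\mathcal X_\sigma^+$ become disjoint unions over the faces lifting $\alpha$ (see [BDIKP, §§2.2.9, 8.1.5] for the étale case). The isomorphism classes of lifts are their $\operatorname{Aut}(\alpha)$-orbits. So a sum of the form $\bigoplus_\alpha(g_{\alpha*}\Lambda_\alpha)^{\operatorname{Aut}(\alpha)}$ restricts to a sum of the same form.

**2.1.4. Purity and vanishing cycles.** We use two known results.

- The functor $p_*$ preserves purity and commutes with vanishing cycles [Ki2, Theorem 1.1, Corollary A.2].
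- The functor $M\mapsto M_\sigma$ preserves purity [Br] and commutes with vanishing cycles [Ri, Des]. In a local model it is, up to a twist, Braden's hyperbolic localization.

The commutation isomorphisms are the natural exchange maps. They are therefore compatible with $\mathrm{Ind}_\sigma$ and with the action of Chern characters.

### 2.2 Three lemmas

**Lemma 2.2.1.** *In a local model centred at $z$, restriction gives $\mathrm H^*((p_*N)_z)\cong\mathrm H_G^*(N_x)$ for every bounded constructible complex $N$.*

*Proof.* Embed $Y$ in a representation $V$ with $x=0$, and let $q\colon V\to V/\!\!/G$ be the quotient. By the Leray spectral sequence for $\mathrm BG$, it suffices to prove $(q_*N)_{q(0)}\cong N_0$ for the underlying sheaves.

Fix a Hermitian norm invariant under a maximal compact subgroup. The points where $\|v\|^2$ is critical along the orbit form a closed cone, which meets $q^{-1}(q(0))$ only at $0$ [KN]. Given $r>0$, it follows by homogeneity that all such points over a small enough compact neighbourhood $\Omega$ of $q(0)$ have norm less than $r$.

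The extension by zero of $N|_{q^{-1}\Omega}$ is $G$-equivariant, so its microsupport is conormal to the orbits. The microlocal Morse lemma [KaS, Corollary 5.4.19] gives
$$
R\Gamma(q^{-1}\Omega,N)\cong R\Gamma(q^{-1}\Omega\cap\{\|v\|<r\},N).
$$
Now pass to the colimit over $\Omega$ and $r$. ∎

**Lemma 2.2.2.** *Let $K$ be bounded below and pure of weight zero on an algebraic space. Let $i$ be the inclusion of an irreducible closed subspace $Z$, and let $z\in Z$ be very general. Then*
$$
K^Z:=\operatorname{im}\bigl(\mathrm H^*((i^!K)_z)\to\mathrm H^*(K_z)\bigr)
$$
*is, functorially in $K$, the stalk at $z$ of the summand of ${}^{\rm p}\mathcal H(K)$ with strict support $Z$. Its degree $k$ part is pure of weight $k$.*

*Proof.* Write $K$ as a countable sum of shifted simple Hodge modules. A summand whose support does not contain $Z$ vanishes at $z$. For a simple module whose support strictly contains $Z$, the source lies in degrees $>-\dim Z$ and the target in degrees $<-\dim Z$, so the map is zero. The remaining summands are shifted pure variations of Hodge structure near $z$, and contribute their whole stalks. A morphism between sums of these acts on stalk cohomology through perverse cohomology. ∎

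In particular, $K^Z$ detects kernels, images and equality of morphisms between summands with strict support $Z$.

**Lemma 2.2.3.** *Let $\Gamma\subset\mathrm{GL}(F)$ be finite, and let $\Lambda$ be a $\Gamma$-equivariant torsion-free $\operatorname{Sym}(F^\vee)$-module in a $\mathbb Q$-linear abelian category. No non-zero submodule of $\Lambda$ maps to zero in $\Lambda_\Gamma$.*

*Proof.* If $\iota$ is the inclusion of such a submodule, then $\sum_\gamma\gamma(s)\cdot\gamma\iota=0$ for every homogeneous polynomial $s$. Distinct field automorphisms are linearly independent, so there are homogeneous $s_1,\dots,s_{|\Gamma|}$ with $\delta=\det(\gamma(s_j))\ne0$. Cramer's rule gives $\delta\iota=0$, so $\iota=0$. ∎

## 3 Cohomological integrality for general coefficients

### 3.1 Statement

**Definition 3.1.1.** A complex $M$ on $\mathcal X$ is *locally critical* if, étale locally on $X$, there are a closed embedding of the classical stack in $\mathcal U=Y/G$, with $Y$ affine and $G$ reductive, a function $f$ on $\mathcal U$ and a pure complex $N$ on $\mathcal U$, such that $\varphi_fN$ is the extension by zero of $M$. We call $(\mathcal U,f,N)$ a *chart*.

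Pure complexes are locally critical: take $f=0$. If $M$ is locally critical, so is $M_\sigma$, by §2.1.4.

**Definition 3.1.2.** A *local bundle* on $\mathcal X_\alpha$ is a vector bundle on $\mathcal X_\alpha\times_{X_\alpha}V$, with $V\to X_\alpha$ étale and $V$ connected. The *cuspidal part*
$$
C_\sigma\subset{}^{\rm p}\mathcal H(p_{\alpha*}M_\sigma)
$$
is the largest subobject whose pullback to $V$ is killed by $\mathrm{ch}_k(E)$, for every $k\geq1$ and every local bundle $E$ of $F$-weight zero.

For pure $M$, the proof will show that this agrees with §1.2.2.

**Theorem 3.1.3.** *Let $M$ be locally critical.*

*(a) The object $C_\sigma$ has a unique $S_\alpha$-module structure for which $\mathrm{ch}_k(E)$ acts as $\mathrm{ch}^\alpha_k(E)$ for all local bundles $E$. Étale locally, $C_\sigma\cong B\otimes S_\alpha$ with $B$ bounded.*

*(b) Let $\Lambda_\alpha$ be the quotient of $\bigoplus_\sigma C_\sigma$ by the largest $S_\alpha$-submodule whose direct image is killed by $\mathrm{Ind}$. Then $\Lambda_\alpha$ is torsion-free. Each $C_\sigma\to\Lambda_\alpha$ is injective, with cokernel killed by a non-zero element of $S_\alpha$.*

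*(c) Hall induction gives an isomorphism $\bigoplus_\alpha(g_{\alpha*}\Lambda_\alpha)^{\operatorname{Aut}(\alpha)}\cong{}^{\rm p}\mathcal H(p_*M)$.*

*(d) For a perfect complex $E$ on $\mathcal X$, the class $\mathrm{ch}_k(E)$ acts on the summand indexed by $\alpha$ as $\mathrm{ch}_k^\alpha(E)$.*

*(e) The formation of $C_\sigma$ and $\Lambda_\alpha$ commutes with étale base change on $X$. Both vanish unless $\alpha$ is special.*

**3.1.4.** Let $\mathrm{Ind}^\flat$ be the map from $\bigoplus_\sigma C_\sigma$ obtained from $\mathrm{Ind}$, degree by degree, by the adjunction between $g_{\alpha*}$ and ${}^{\rm p}\mathcal H^0g_\alpha^!$. The submodule in (b) is $\bigcap_s\ker(\mathrm{Ind}^\flat\circ s)$, with $s\in S_\alpha$ homogeneous. It is $\operatorname{Aut}(\alpha)$-stable, and it commutes with étale base change as soon as the $C_\sigma$ do. By §2.1.2, $\mathrm{Ind}$ factors through the coinvariants of $g_{\alpha*}\Lambda_\alpha$.

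### 3.2 Proof for pure complexes

**3.2.1. Types.** A point of $\mathcal X_\alpha$ is closed if and only if its image $x\in\mathcal X$ is closed [Lu]. A closed point lies over $X^{\rm s}_\alpha$ exactly when its torus is maximal in $G_x$.

Maximal tori are conjugate, so each $z\in X$ lies in $g_\alpha(X_\alpha^{\rm s})$ for a unique face $\alpha$ up to isomorphism. We call it the *type* of $z$. The fibre $g_\alpha^{-1}(z)$ is then a single $\operatorname{Aut}(\alpha)$-orbit in $X_\alpha^{\rm s}$, whose stabilizer is the Weyl group of $G_x$.

A local model has finitely many conjugacy classes of stabilizers of closed orbits. Hence the type is constructible, and we define the type of an irreducible subspace to be that of its general point.

**Proposition 3.2.2.** *Let $M$ be pure, and let $C'_\sigma\subset{}^{\rm p}\mathcal H(p_{\alpha*}M_\sigma)$ be the sum of the simple summands whose support meets $X_\alpha^{\rm s}$. Then (a)–(d) hold with $C'_\sigma$ in place of $C_\sigma$, and $C'_\sigma$ is globally free. The summand indexed by $\alpha$ in (c) consists of the simple summands with support of type $\alpha$.*

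*If $\mathcal X=Y/G$ is an affine quotient, and $E_0$ is the bundle on $\mathcal X_\alpha\subset Y^T/L$ given by a faithful representation of $L/T$, then $C'_\sigma=\ker\mathrm{ch}_2(E_0)$.*

The proof occupies the rest of §3.2. Put $K=p_*M$ and $S=S_\alpha$.

**3.2.3. The module structure.** Chern characters preserve the decomposition by strict support, so they act on $C'_\sigma$. Over $X_\alpha^{\rm s}$, the stack $\mathcal X_\alpha$ is étale locally $Y^T/L$ with $L^\circ=T$ central, and then $\mathrm H^*(\mathrm BL)=S$. By Lemma 2.2.1, $\mathrm{ch}_k(E)$ acts on the stalks of $p_{\alpha*}M_\sigma$ there as $\mathrm{ch}_k^\alpha(E)$.

By Lemma 2.2.2, every polynomial relation among the classes $\mathrm{ch}^\alpha_k(E)$ therefore holds among the operators on $C'_\sigma$. The weights of local line bundles span $F^\vee$. Their first Chern classes thus define local $S$-module structures, which are unique and glue.

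By semisimplicity, choose a complement $B$ to $S_{>0}C'_\sigma$ in $C'_\sigma$. We claim that $B$ is bounded and $B\otimes S\to C'_\sigma$ is an isomorphism. This can be checked locally on $X_\alpha^{\rm s}$. There $C'_\sigma$ is a direct summand of the perverse cohomology of the direct image from $Y^T\times\mathrm BT$. A pure complex on $Y^T\times\mathrm BT$ is a finite sum of shifted Hodge modules, each pulled back from $Y^T$. So that perverse cohomology is free on a bounded object, and the claim follows from the graded Nakayama lemma.

**3.2.4. Reduction to a stalk.** Since $g_\alpha$ is finite, all supports of $g_{\alpha*}C'_\sigma$ have type $\alpha$. It remains to study each irreducible $Z\subset X$ of type $\alpha$ at a very general point $z$. By §§2.1.3 and 3.1.4, we may pass to a local model $Y/G$ centred at $z$.

Now $T\subset G$ is a maximal torus. Points of $Y^T$ have closed orbits, so $x$ is the only one over $z$. After shrinking, $Y^T$ is connected. Then
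$$
\mathcal X_\alpha=Y^T/L,\qquad X_\alpha^{\rm s}=X_\alpha,\qquad\operatorname{Aut}(\alpha)=W:=\mathrm N_G(T)/L .
$$
As $z$ is general and has a single preimage, $g_\alpha^{-1}(Z)_{\rm red}\to Z$ is an isomorphism near $z$. Put
$$
A_\sigma=(g_{\alpha*}p_{\alpha*}M_\sigma)^Z,\quad A=\bigoplus_\sigma A_\sigma,\quad H=\mathrm H_L^*(M_x),\quad\bar H=H\otimes_S\operatorname{Frac}S .
$$
Each $A_\sigma$ is free of finite rank by §3.2.3. Lemma 2.2.1 gives $K^Z\subset\mathrm H_G^*(M_x)=H^W$. The part of $g_{\alpha*}\Lambda_\alpha$ with strict support $Z$ has as its stalk the quotient of $A$ by the largest $S$-submodule killed by $\mathrm{Ind}\colon A\to K^Z$.

**3.2.5. The map $A\to K^Z$ is surjective.** Let $X_1=g_\alpha(X_\alpha)$ and $\mathcal X_1=p^{-1}(X_1)$, with closed inclusions $i_1$ and $\iota$. We first show that the proper representable map
$$
e\colon\coprod_\sigma\mathcal X_\sigma^+\to\mathcal X_1
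$$
is surjective. Let $y\in Y$ lie over $X_1$. By the Hilbert–Mumford criterion, some cocharacter $\lambda$ takes $y$ to a limit $y_0$ with closed orbit. The stabilizer of $y_0$ has maximal rank and contains $\lambda$. After conjugating, $\lambda$ lies in $T$ and $y_0\in Y^T$. In a linear embedding, $y-y_0$ has only $\lambda$-positive weights. These stay positive when $\lambda$ is perturbed into a chamber $\sigma$, so $y\in Y^{\sigma,+}$.

If $N$ has weights $\le0$ on $\mathcal X_1$, the fibre of $N\to e_*e^*N$ has weights $\le-1$. Indeed, upper bounds on weights can be checked on stalks [Sa, §4.6]. The stalk at $y$ is $N_y\otimes\widetilde{R\Gamma}(e^{-1}(y))[-1]$, and the reduced cohomology of a non-empty proper variety has weights $\le0$.

Dually, the cone of $e_*e^!\iota^!M\to\iota^!M$ has weights $\ge1$. Since $p_*$ does not lower weights, the same holds for the cone of
$$
\bigoplus_\sigma g_{\alpha*}p_{\alpha*}M_\sigma\to i_{1*}i_1^!K .
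$$
The part of ${}^{\rm p}\mathcal H^k(K)$ with strict support $Z$ is a summand of ${}^{\rm p}\mathcal H^k(i_{1*}i_1^!K)$ of weight $k$. It maps to zero in ${}^{\rm p}\mathcal H^k$ of the cone, whose weights exceed $k$. So it lies in the image of $\mathrm{Ind}$.

**3.2.6. The map $K^Z\to\bar H$ is injective.** Consider the spectral sequence of $S$-modules and mixed Hodge structures
$$
E_2^{a,b}=S^a\otimes\mathrm H^b(M_x)^{L/T}\Longrightarrow H^{a+b}.
$$
Terms of total degree $k$ have weights $\le k$. Hence no differential hits $\mathrm{Gr}^W_k$ in total degree $k$. It follows that $\bigoplus_k\mathrm{Gr}_k^WH^k$ has a finite filtration whose subquotients are submodules of free $S$-modules.

This quotient of $H$ is therefore torsion-free. By the purity statement in Lemma 2.2.2, $K^Z$ injects into it. Thus $K^Z$ meets the torsion of $H$ trivially.

**3.2.7. The kernel of Hall induction.** Factor $\mathrm{ev}_\sigma$ as
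$$
Y^{\sigma,+}/P_\sigma\xrightarrow{\ \kappa\ }Y/P_\sigma\xrightarrow{\ \pi\ }Y/G .
$$
Here $\kappa$ is a closed immersion, and $\pi$ is smooth and proper of a relative dimension $d$ independent of $\sigma$. By the contraction principle, $\mathrm{gr}_{\sigma*}$ is restriction to $Y^T/L$. So $\kappa_*\kappa^!\to\mathrm{id}$ gives
$$
\mu_\sigma\colon M_\sigma\to\mathbb L^{-d}\otimes\mathrm{tot}_\alpha^*M .
$$

The cone of $\mu_\sigma$ is the restriction of a direct image from $(Y\setminus Y^{\sigma,+})/L$. Embed $Y$ in a representation $V$. The Euler class $\mathrm{eu}(V/V^T)\in S$ is non-zero and vanishes on $(Y\setminus Y^T)/L$, so it kills this cone.

Consequently, after tensoring with $\operatorname{Frac}S$, the map $\mu_\sigma$ induces isomorphisms on both the source and the target of the map whose image defines $A_\sigma$. It therefore embeds the free module $A_\sigma$ in $\bar H$, and the $\operatorname{Frac}S$-span of the image is independent of $\sigma$. Define
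$$
\nu=\sum_\sigma\frac{\mu_\sigma}{\mathrm{eu}(\mathfrak g/\mathfrak p_\sigma)}\colon A\to\bar H .
$$
This map is $S$-linear and $W$-equivariant.

By Lemma 2.2.1 and proper base change, the stalk of $\mathrm{Ind}_\sigma$ is $\mu_\sigma$ followed by integration over $G/P_\sigma$. The $T$-fixed points of $G/P_\sigma$ form one free $W$-orbit. The localization formula [AB] gives, as maps to $\bar H$,
$$
\mathrm{Ind}=\sum_{\gamma\in W}\gamma\circ\nu .
$$

By §3.2.6, $\mathrm{Ind}$ factors through an injection $\nu(A)_W\to K^Z$. By §3.2.5 this is a bijection. Lemma 2.2.3 shows that $\ker\nu$ is the largest submodule killed by $\mathrm{Ind}$. So the stalk of $\Lambda_\alpha$ described in §3.2.4 is
$$
\nu(A)=\sum_\sigma\nu(A_\sigma)\subset\bar H.
$$
It is torsion-free and contains each $A_\sigma$ with finitely generated torsion quotient. Only finitely many supports occur in the $C'_\sigma$, by §3.2.3. This proves (b) and (c).

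**3.2.8. Chern characters.** The class $\mathrm{ch}_k(E)$ acts on $K^Z\subset H$ as $\mathrm{ch}_k^\alpha(E)$, which proves (d).

For the last assertion, apply (b)–(d) to the pure complex $M_\sigma$ on $\mathcal X_\alpha$. The types of its summands are given by tori $T'\supset T$, and $C'_\sigma$ is the part with $T'=T$. The class $\mathrm{ch}_2(E_0)$ acts through half the sum of the squares of the $T'$-weights of $E_0$. This is zero if $T'=T$. Otherwise it is non-zero, and acts injectively by (b). ∎

### 3.3 Proof in general

**3.3.1. Extending bundles.** Let $\mathcal X\subset\mathcal U$ be closed. Étale locally on $X$, every vector bundle $E$ on $\mathcal X$ is restricted from $\mathcal U$. To see this, take a local model of $\mathcal U$ at a closed point $x$, and let $E'$ be the bundle given by the $G_x$-representation $E_x$. Since $p_*$ is exact on coherent sheaves, the identity of $E_x$ extends locally to a map $E'|_{\mathcal X}\to E$. Since $p$ is closed, this map is invertible over a neighbourhood of $p(x)$. The same argument applies to local bundles on $\mathcal X_\alpha\subset\mathcal U_\alpha$.

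**3.3.2. Proof of Theorem 3.1.3.** Take a chart $(\mathcal U,f,N)$. Apply Proposition 3.2.2 to $N$, and then apply the exact functor $\varphi_f$. By §§2.1.3–2.1.4 we obtain free $S_\alpha$-modules
$$
C''_\sigma=\varphi_fC'_\sigma|_{X_\alpha}\subset{}^{\rm p}\mathcal H(p_{\alpha*}M_\sigma)
$$
and equivariant quotients $\Lambda''_\alpha$ of $\bigoplus_\sigma C''_\sigma$. By exactness, these have the properties asserted in (b) and (c).

By §3.3.1, $\mathrm{ch}_k(E)$ acts on $C''_\sigma$ as $\mathrm{ch}_k^\alpha(E)$ for every local bundle $E$. Also $C''_\sigma=\ker\mathrm{ch}_2(E_0)$, again by exactness. These two facts show that $C''_\sigma$ is the cuspidal part, on the chart and after any further étale base change. Hence the subobjects $C''_\sigma$ from different charts agree on overlaps and glue to $C_\sigma$. Their module structures glue by uniqueness. This proves (a) and, with §3.1.4, the base change statement in (e).

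Lemma 2.2.3, applied to $g_{\alpha*}\Lambda''_\alpha$, shows that $\mathrm{Ind}$ kills no non-zero submodule of $\Lambda''_\alpha$. So $\Lambda_\alpha=\Lambda''_\alpha$ on the chart, and (b) and (c) follow. Part (d) is local and follows from §3.3.1, because a perfect complex on a local model is a bounded complex of vector bundles.

Finally, suppose that $\alpha$ is not special, so that $\mathcal X_{\alpha'}=\mathcal X_\alpha$ for some $F'\supsetneq F$. Then $C_\sigma$ lies in the cuspidal part of ${}^{\rm p}\mathcal H(p_{\alpha*}M_\sigma)$ taken with respect to $F'$. The latter is torsion-free over $S_{\alpha'}$, by (a) applied to $M_\sigma$ on $\mathcal X_\alpha$. Locally there is a line bundle whose $F'$-weight is non-zero and vanishes on $F$. Its first Chern class both kills $C_\sigma$ and acts injectively on it. So $C_\sigma=0$. ∎

## 4 Cohomological integrality for $(-1)$-shifted symplectic stacks

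### 4.1 BPS sheaves

**4.1.1.** Let $\mathcal X$ be as in Theorem 1.2.5, with orientation $o$, and take $M=\varphi_{\mathcal X}$. We use two facts, neither of which requires symmetry.

- Étale locally on $X$, we have $\mathcal X=\mathrm{Crit}(f)$ and $\varphi_{\mathcal X}\cong\varphi_f\mathcal{IC}_{\mathcal U}$, where $\mathcal U=Y/G$ with $Y$ smooth affine and $G$ reductive [BDIKP, Theorem 3.1.5, §§6.1.5, 6.2.1]. In particular $M$ is locally critical.
- The stack $\mathcal X_\alpha$ is $(-1)$-shifted symplectic, with an orientation $\sigma^\star o$ for each chamber. Up to a power of $\mathbb L^{1/2}$, the complex $M_\sigma$ is its Donaldson–Thomas sheaf. This is the integral isomorphism of [KPS]; see [BDIKP, §6.2.3] and [Des].

**4.1.2. Computation in a chart.** Let $N=\mathcal{IC}_{\mathcal U}$, and let $n_w$ be the rank of the weight $w$ part of $\mathbb T_{\mathcal U}|_{\mathcal U_\alpha}$. Then $r_w=n_w-n_{-w}$. Write $n^+$ and $n^-$ for the sums of the $n_w$ over weights positive and negative on $\sigma$. Since all stacks in the correspondence are smooth,
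$$
N_\sigma=\mathbb L^{(n^--n^+)/2}\otimes\mathcal{IC}_{\mathcal U_\alpha},\qquad n^--n^+=2\deg e_\sigma-\rho_\alpha ,
$$
where $\deg$ is the polynomial degree.

If $U_\alpha^{\rm s}$ is non-empty, it is irreducible of dimension $\dim\mathcal U_\alpha+\dim F$ and has finite quotient singularities. Over it, the cohomology sheaves of $p_{\alpha*}\mathbb Q$ form the constant sheaf $S_\alpha$. So in all cases
$$
C'_\sigma=\mathcal{IC}^\circ_{U_\alpha}\otimes S_\alpha\cdot1_\sigma,
$$
where the generator $1_\sigma$ has the same degree and twist as $e_\sigma\in J_{\alpha,\rm vir}$.

In §3.2.7 we now have $H=S_\alpha$, and $\mu_\sigma(1_\sigma)$ is the Euler class of the normal space to $Y^{\sigma,+}$. Hence
$$
\nu(1_\sigma)=\prod_{w|_\sigma<0}w^{n_w}=e_\sigma\cdot\prod_{w|_\sigma<0}w^{\min(n_w,n_{-w})}.
$$
The last product is independent of $\sigma$ up to sign. Therefore the module $\Lambda_\alpha$ of $N$ is isomorphic to $\mathcal{IC}^\circ_{U_\alpha}\otimes J_{\alpha,\rm vir}$, with $C'_\sigma$ corresponding to the ideal $e_\sigma S_\alpha$. Applying $\varphi_f$ gives, on the chart,
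$$
\Lambda_\alpha\cong\varphi_f\mathcal{IC}^\circ_{U_\alpha}\otimes J_{\alpha,\rm vir},\qquad C_\sigma\cong\varphi_f\mathcal{IC}^\circ_{U_\alpha}\otimes(e_\sigma S_\alpha)_{\rm vir}.\tag{4.1}
$$

**4.1.3. Proof of Theorem 1.2.5(a).** By (4.1), $C_\sigma$ is globally free on its piece in one degree. Write
$$
C_\sigma=B_\sigma\otimes(e_\sigma S_\alpha)_{\rm vir}
$$
with $B_\sigma$ a monodromic mixed Hodge module. For two chambers $\sigma,\tau$, the subobjects $e_\tau\cdot(B_\sigma\otimes e_\sigma)$ and $e_\sigma\cdot(B_\tau\otimes e_\tau)$ of $\Lambda_\alpha$ coincide, because they do so in every chart.

Since $\Lambda_\alpha$ is torsion-free, this defines canonical isomorphisms $B_\sigma\cong B_\tau$, and they are transitive. They are compatible with $\operatorname{Aut}(\alpha)$ because $\gamma(e_\sigma)=e_{\gamma\sigma}$. Define $\mathcal{BPS}_X^\alpha$ to be the resulting equivariant object.

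The map $\bigoplus_\sigma\mathcal{BPS}_X^\alpha\otimes(e_\sigma S_\alpha)_{\rm vir}\to\Lambda_\alpha$ factors through an equivariant isomorphism
$$
\mathcal{BPS}_X^\alpha\otimes J_{\alpha,\rm vir}\cong\Lambda_\alpha,
$$
as one checks locally by (4.1). Now apply Theorem 3.1.3(c). ∎

**4.1.4.** For connected $\mathcal X$ put $\mathcal{BPS}_X=\mathcal{BPS}_X^{\alpha_{\rm ce}}$. For special $\alpha$, the integral isomorphism identifies $B_\sigma$ with the BPS sheaf of $(\mathcal X_\alpha,\sigma^\star o)$.

If $\mathcal X$ is almost symmetric, then $J_{\alpha,\rm vir}=\mathrm H^*(\mathrm B\mathbb G_{\rm m}^{\dim F})_{\rm vir}$. By (1.2), $\mathcal{BPS}_X$ is then the whole perverse cohomology in degree $\operatorname{crk}\mathcal X$, suitably twisted, which is the definition in [BDIKP]. The identifications between chambers used there are $S_\alpha$-linear and intertwine the inductions on perverse cohomology [BDIKP, §8.2.8]. So they agree with ours.

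### 4.2 Splitting in the derived category

**4.2.1.** We prove Theorem 1.2.5(b). Assume that $\mathcal X$ is connected, and put $K=p_*\varphi_{\mathcal X}$ and $c=\operatorname{crk}\mathcal X$. Let $Q_\alpha$ be the summand of (1.2) indexed by $\alpha$. Say that a subobject $Q\subset{}^{\rm p}\mathcal H(K)$ *lifts* if its inclusion is induced by a morphism $Q\to K$.

**Lemma 4.2.2.** *Let $\alpha$ be special. If $B_\sigma\otimes e_\sigma\subset{}^{\rm p}\mathcal H(p_{\alpha*}M_\sigma)$ lifts for every $\sigma$, then $Q_\alpha$ lifts.*

*Proof.* Monomials in the first Chern classes of a global equivariant parameter act on $C_\sigma$ through a basis of $S_\alpha$. Composing them with the given lift, we see that $C_\sigma$ lifts. Now choose a graded linear section of $\bigoplus_\sigma e_\sigma S_\alpha\to J_\alpha$, compose with the maps $\mathrm{Ind}_\sigma$, and restrict to invariants. ∎

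It therefore suffices to prove the next proposition and apply it to each $(\mathcal X_\alpha,\sigma^\star o)$.

**Proposition 4.2.3.** *Under (i)–(iii), the subobject $\mathbb L^{c/2}\otimes\mathcal{BPS}_X\subset{}^{\rm p}\mathcal H(K)$ lifts.*

*Proof.* We use induction on the maximal rank of a stabilizer minus $c$. For special $\alpha\ne\alpha_{\rm ce}$, the stack $\mathcal X_\alpha$ has larger central rank. By induction and Lemma 4.2.2, $Q_\alpha$ lifts.

Call $\alpha$ *balanced* if all its $r_w$ vanish. The face $\alpha_{\rm ce}$ is balanced. Write ${}^{\rm p}\mathcal H(K)=Q'\oplus Q''$, collecting the balanced faces in $Q'$ and the others in $Q''$. Then $Q''$ lifts. Also $Q'$ lies in perverse degrees $\ge c$, since $J_{\alpha,\rm vir}$ begins in degree $\dim F\geq c$ for balanced $\alpha$.

For odd $k$ we have
$$
\mathrm{ch}_k^\alpha(\mathbb T_{\mathcal X})=\frac2{k!}\sum_{r_w>0}r_ww^k .
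$$
This vanishes for balanced $\alpha$. Otherwise, evaluate it at a point $\xi\in F$ for which the numbers $|w(\xi)|$ with $r_w>0$ are distinct and non-zero. One term dominates for large $k$, so the class is non-zero. There are finitely many special faces, so one $k$ works for all of them. Put $\theta=\mathrm{ch}_k(\mathbb T_{\mathcal X})$.

By Theorem 3.1.3(d), $\theta$ kills $Q'$. On $Q''$ it is a split monomorphism, because multiplication by a non-zero invariant polynomial on $J_\alpha$ has an $\operatorname{Aut}(\alpha)$-equivariant linear retraction.

Let $\iota\colon B\to{}^{\rm p}\mathcal H^c(K)$ be the inclusion to be lifted. The perverse truncations of $K$ give a spectral sequence with
$$
E_2^{a,b}=\bigoplus_{m\in\mathbb Z}\operatorname{Hom}\bigl(B,{}^{\rm p}\mathcal H^b(K)(m)[a]\bigr),
$$
and $\theta$ commutes with its differentials. Since $K$ is bounded below, $\iota$ lifts if all $d_r\iota$ vanish.

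Write $E_2=E'_2\oplus E''$ according to $Q'\oplus Q''$. Since $Q''$ lifts, $E''$ consists of permanent cycles. The operator $\theta$ preserves $E''$ and is injective on it, while $E'_2=\ker\theta$.

Suppose that $E_r=E'_r\oplus E''$ with $E'_r=\ker\theta$. Then $d_r$ preserves $E'_r$ and vanishes on $E''$. So the same decomposition holds on the next page, with $E'_{r+1}=\mathrm H(E'_r,d_r)$.

As $\iota\in E_2'$, the class $d_r\iota$ lies in a subquotient of $(E'_2)^{r,\,c-r+1}$. This group is zero for $r\ge2$, because $Q'$ lies in degrees $\ge c$. ∎

The resulting splitting depends on choices. Only (1.2) is claimed to be canonical.

### 4.3 The role of assumptions (ii) and (iii)

**4.3.1. Perverse cohomology needs neither.** Suppose that $\mathcal X$ satisfies only (i). Its local models satisfy (ii). The spaces $X_\alpha$, the sheaves $\mathcal{BPS}^\alpha_X$ and the isomorphism (1.2) are compatible with étale base change and with isomorphisms of faces. The ideal $J_\alpha$ depends only on the ranks $r_w$. So these data glue, and give
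$$
\bigoplus_\alpha\bigl(g_{\alpha!}\mathcal{BPS}^\alpha_X\otimes J_{\alpha,\rm vir}\bigr)_{\operatorname{Aut}(\alpha)}\cong{}^{\rm p}\mathcal H(p_*\varphi_{\mathcal X}).
$$
We use $g_{\alpha!}$ and coinvariants because $g_\alpha$ is now only locally a disjoint union of finite maps, and $\operatorname{Aut}(\alpha)$ may be infinite. Over a local model the left side is the finite sum in (1.2).

**4.3.2. Proof of Theorem 1.2.6.** Let $C$ be an irreducible projective rational nodal curve. Its fundamental group is free on the nodes, and its universal cover $\widetilde C$ is a tree of projective lines, étale over $C$. A lattice $\Pi$ with an action of $\pi_1(C)$ thus defines a torus $\Pi\otimes\mathbb G_{\rm m}$ over $Y=C\times\mathbb P^1$.

Given a non-torsion class $a\in\mathrm H^1(\pi_1(C),\Pi)$, let $q\colon\mathcal Y\to Y$ be the gerbe with class
$$
a\cup[\mathcal O_{\mathbb P^1}(1)]\in\mathrm H^2_{\text{ét}}(Y,\Pi\otimes\mathbb G_{\rm m}).
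$$
Its topological class $\beta=\pm a\cup c_1(\mathcal O(1))\in\mathrm H^3(Y,\Pi_{\mathbb Q})$ is non-zero.

The scheme $Y$ is a local complete intersection, so $\mathcal Y$ is quasi-smooth. Put $\mathcal X=\mathrm T^*[-1]\mathcal Y$, with its standard orientation. Its classical truncation is $\mathcal Y\times_YX$, where $\pi\colon X\to Y$ is the classical truncation of $\mathrm T^*[-1]Y$. Thus $\mathcal X$ satisfies (i). It is orthogonal, since its stabilizers act trivially on tangent spaces.

We now work with constructible sheaves and ignore overall shifts. A perverse sheaf on a torus gerbe descends, so $\varphi_{\mathcal X}=p^*B$ with $B$ perverse. Dimensional reduction [Ki1, Theorem 4.14] identifies the direct image of $\varphi_{\mathcal X}$ on $\mathcal Y$ with $\mathbb D\mathbb Q_{\mathcal Y}$. By smooth base change, $q^*\pi_*B\cong q^*\mathbb D\mathbb Q_Y$. Since $\mathbb D\mathbb Q_Y$ is a shifted perverse sheaf, it follows that $\pi_*B\cong\mathbb D\mathbb Q_Y$.

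The perverse cohomology sheaves of $p_*\varphi_{\mathcal X}$ are $B\otimes\operatorname{Sym}^k\Pi_{\mathbb Q}^\vee$. If this complex split, we would obtain
$$
\mathrm H^*(\mathcal Y,q^*\mathbb D\mathbb Q_Y)\cong\bigoplus_k\mathrm H_{-*}(Y,\operatorname{Sym}^k\Pi^\vee_{\mathbb Q})[-2k].
$$
The right side is the second page of the Leray spectral sequence computing the left side, and it is finite-dimensional in each degree. So the spectral sequence would degenerate. But its transgression
$$
d_3\colon\mathrm H_3(Y,\Pi_{\mathbb Q}^\vee)\to\mathrm H_0(Y,\mathbb Q)
$$
is cap product with $\pm\beta$, which is non-zero by duality. Hence $p_*\varphi_{\mathcal X}$ does not split.

For the first example, take one node and $\Pi=\mathbb Z$. Every $\mathcal X_\alpha$ is $\mathcal X$, so (ii) holds.

For the second, take two nodes and $\Pi=\mathbb Z^2$. Let $\pi_1(C)$ act faithfully through a Schottky subgroup of $\mathrm{SL}_2(\mathbb Z)$, so that no non-trivial element fixes a non-zero vector. An Euler characteristic count shows that $\mathrm H^1(\pi_1(C),\Pi_{\mathbb Q})\neq0$, so $a$ exists. For every face with $F\ne0$, the stack $\mathcal X_\alpha$ is the pullback of $\mathcal X$ to $\widetilde C$. There the torus splits and the gerbe is trivial, so (iii) holds. ∎

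## 5 Applications

### 5.1 Intersection cohomology of singular stacks

We prove the last assertion of Theorem 1.2.3. Let $\mathcal X$ be irreducible, $M=\mathcal{IC}_{\mathcal X}$ and $\alpha=\alpha_{\rm ce}$. There is one chamber, and $M_\sigma=M$. If $X^{\rm s}_\alpha$ is empty, then $C_\sigma=0$.

Otherwise, §3.2.3 shows that over $X^{\rm s}_\alpha$ the object $C_\sigma$ is locally a summand of the direct image of $\mathcal{IC}_{Y^T}\otimes S_\alpha$, suitably twisted, under a finite quotient map. So it has strict support $X$. Over a dense open set on which $\mathcal X_{\rm red}$ is smooth, it is constant with fibre $S_\alpha$. Hence it is $\mathcal{IC}_X\otimes\mathrm H^*(\mathrm B\mathbb G_{\rm m}^{\operatorname{crk}\mathcal X})_{\rm vir}$. ∎

### 5.2 Quasi-smooth stacks

**Corollary 5.2.1.** *Let $\mathcal Y$ be a quasi-smooth derived stack satisfying (i)–(iii), with good moduli space $p\colon\mathcal Y\to Y$. Put $\mathcal X=\mathrm T^*[-1]\mathcal Y$, and let $h_\alpha\colon X_\alpha\to Y$ be the natural map. Then*
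$$
\mathbb L^{\operatorname{vdim}\mathcal Y/2}\otimes p_*\mathbb D\mathbb Q_{\mathcal Y}\cong\bigoplus_{(F,\alpha)\in\mathsf{Face}^{\rm sp}(\mathcal X)}\bigl(h_{\alpha*}\mathcal{BPS}^\alpha_X\otimes J_{\alpha,\rm vir}\bigr)^{\operatorname{Aut}(\alpha)} .
$$
*Here $r_w=n_w-n_{-w}$, where $n_w$ is the rank of the weight $w$ part of $\mathbb T_{\mathcal Y}$.*

*Proof.* The stack $\mathcal X$ satisfies (i) and (ii), and $\mathcal X_\alpha=\mathrm T^*[-1]\mathcal Y_\alpha$ [BDIKP, §8.1.8]. Equivariant parameters pull back from $\mathcal Y_\alpha$. By dimensional reduction [Ki1], in the form of [BDIKP, §6.2.1], the left side is the direct image of $\varphi_{\mathcal X}$ on $Y$. Apply Theorem 1.2.5(b). ∎

This covers smooth and $0$-shifted symplectic stacks, as well as all local complete intersections.

### 5.3 Examples

**5.3.1. Calabi–Yau threefolds with any polarization.** Consider the stack of Gieseker semistable sheaves with fixed Hilbert polynomial on a smooth projective Calabi–Yau threefold. It is a GIT quotient stack, so it satisfies (i)–(iii) [BDIKP, §2.3.7, Lemma 9.1.3], and it is orientable [JU]. Theorem 1.2.5 applies with no genericity condition on the polarization.

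Special faces come from decompositions into classes $\gamma_1,\dots,\gamma_n$ [BDIKP, §2.4.4], and $r_{t_i-t_j}=\chi(\gamma_i,\gamma_j)$. The ideal $J_\alpha\subset\mathbb Q[t_1,\dots,t_n]$ is generated by
$$
\prod_{i<j}(t_{\pi(i)}-t_{\pi(j)})^{\max(\chi(\gamma_{\pi(i)},\gamma_{\pi(j)}),\,0)},\qquad\pi\in\mathfrak S_n .
$$

**5.3.2. The ideals need not be principal.** Let $\mathbb G_{\rm m}^2$ act on $\mathbb A^3$ with weights $t_1$, $t_2$ and $-t_1-t_2$, and let $\mathcal X=\mathrm{Crit}(x_1x_2x_3)$. The good moduli space of the chart is $\mathbb A^1$, with coordinate $x_1x_2x_3$, so $\mathcal{BPS}_X=0$. Faces of dimension one have $U_\alpha^{\rm s}=\emptyset$. The face of dimension two has $\rho_\alpha=3$ and $J_\alpha=(t_1,t_2)$. Therefore
$$
\mathrm H^*(\mathcal X,\varphi_{\mathcal X})\cong\mathbb L^{-1/2}\otimes(t_1,t_2).
$$
As a $\mathbb Q[t_1,t_2]$-module this is torsion-free but not free. So no choice of BPS sheaves and degree shifts makes (1.1) hold here compatibly with Chern classes.
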